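\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.9cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Kt}{\operatorname{K}}
\newcommand{\KKt}{\operatorname{KK}}
\newcommand{\F}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\HR}{H_{\mathbb R}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bE}{\mathbf E}
\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\ep}{\varepsilon}

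\begin{document}

\title[$C^*$-algebras from twisted Fock spaces]{On the K-theory and stability of $C^*$-algebras from twisted Fock spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $q$-Gaussian $C^*$-algebras have the $\Kt$-theory of a point, and hence no non-trivial projections, for all $-1<q<1$ and any number of generators. In finite dimensions we obtain a $\KKt$-equivalence with $\mathbb C$, for every Yang--Baxter twist of norm less than one and every compatible real subspace. It is implemented by a finitely summable Fredholm module, which comes from the essential commutation of left and right creation operators. Further, we settle the stability problem of J{\o}rgensen, Schmitt and Werner for all such twists: the Fock representation of the universal $C^*$-algebra of the twisted commutation relations is faithful, and this algebra is the Cuntz--Toeplitz algebra.
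\end{abstract}

\maketitle

\section{Introduction}

This paper deals with two problems about $C^*$-algebras of deformed commutation relations. The first is to compute the $\Kt$-theory of the $q$-Gaussian algebras and, in particular, to decide whether a polynomial in $q$-Gaussian variables can have a gap in its spectrum. The second is to decide whether the universal $C^*$-algebra of the relations depends on the deformation. We solve both on the whole range of the deformation parameter.

The relations in question are $a_i^*a_j-qa_ja_i^*=\delta_{ij}$, where $1\le i,j\le n$ and $-1<q<1$. Bo\.zejko and Speicher \cite{BS1} realised them on a Fock space, and the operators $a_i+a_i^*$ on that space generate the $q$-Gaussian algebra \cite{BKS}. Later they replaced $q$ by a self-adjoint solution $T$ of the Yang--Baxter equation, which we call a \emph{twist} \cite{BS2}. For $q=0$, the $a_i$ generate the Cuntz--Toeplitz algebra $\mathcal E_n$ and the $a_i+a_i^*$ form a free semicircular family.

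Our approach comes from the work of Gerontogiannis \cite{Ger} on Smale spaces. There, two algebras act on one Hilbert space, and their commutators split into blocks of exponentially growing rank and exponentially decaying norm. Comparing the two rates puts the commutators in a Schatten ideal. Holomorphic functional calculus then turns Fredholm operators built from one algebra into finitely summable Fredholm modules over the other. On a twisted Fock space, the left and right creation operators are related in the same way. We show that the resulting Fredholm module determines the $\Kt$-theory, and that the same decay of norms determines the structure of the universal algebra.

The following combines Theorems \ref{thm:faithful}, \ref{thm:KK} and \ref{thm:stable}. The notation is explained in Subsection \ref{sec:primer}.

\begin{thm*}
Let $T$ be a twist with $\|T\|<1$ on a Hilbert space $H$ of finite dimension $n\ge1$.
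\begin{enumerate}[(1)]
\item For every compatible real subspace $\HR\subset H$, the unital inclusion $\mathbb C\to A_T(\HR)$ is a $\KKt$-equivalence. Its inverse is given by an explicit Fredholm module, which is $p$-summable on polynomials for every $p>\log n/\log\|T\|^{-1}$.
\item The Fock representation of the universal $C^*$-algebra $\cW_T$ is faithful, and $\cW_T\cong\mathcal E_n$.
\end{enumerate}
\end{thm*}

Part (1) covers the $q$-Gaussian, mixed $q$-Gaussian and $q$-Araki--Woods algebras. For these, the computation of $\Kt$-theory passes to infinitely many generators (Corollary \ref{cor:infinite}). It follows that every self-adjoint polynomial in $q$-Gaussian variables has an interval as its spectrum (Corollary \ref{cor:gaps}). We do not address the finer question of whether the $q$-Gaussian algebras on $n$ generators are mutually isomorphic.

\subsection{A primer on twisted Fock spaces}\label{sec:primer}
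A \emph{twist} on $H$ is a self-adjoint operator $T$ on $H\otimes H$ such that
\[
(T\otimes1)(1\otimes T)(T\otimes 1)=(1\otimes T)(T\otimes1)(1\otimes T).
\]
If $\|T\|<1$, there is a universal unital $C^*$-algebra $\cW_T$ for the \emph{Wick relations}
\begin{equation}\label{eq:wickcoord}
a_i^*a_j=\delta_{ij}+\sum_{k,l}\langle e_i\otimes e_k,T(e_j\otimes e_l)\rangle\,a_ka_l^*,
\end{equation}
where $(e_i)$ is an orthonormal basis of $H$ and inner products are linear on the right. The scalar case is that of $q$ times the flip. The \emph{Fock representation} sends $a_i$ to a creation operator $\ell(e_i)$ on the twisted Fock space, and we denote its image by $\cT_T$. For a real-linear subspace $\HR\subset H$ we put
\[
A_T(\HR)=C^*(1,\ s(h):h\in\HR),\qquad s(h)=\ell(h)+\ell(h)^*.
\]
Compatibility of $\HR$ with $T$ is a crossing symmetry condition (Definition \ref{def:comp}). It is automatic in the scalar case, and also for $\HR=H$, where $A_T(H)=\cT_T$.

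The $\Kt$-theory of the semicircular algebra follows from Germain's work on free products \cite{Germain}. Guionnet and Shlyakhtenko \cite{GS} proved by free transport that the $q$-Gaussian algebra on $n$ generators is isomorphic to the semicircular one when $|q|$ is below a small threshold depending on $n$. See \cite{Nelson,NZ} for non-tracial and mixed versions. For infinitely many generators and $q\ne0$ there is no such isomorphism \cite{BCKW}. To our knowledge, the $\Kt$-groups of the Gaussian algebras on two or more generators were not known outside these perturbative ranges.

The stability problem goes back to J{\o}rgensen, Schmitt and Werner \cite{JSW1,JSW2}, who obtained $\cW_T\cong\mathcal E_n$ for small deformations, namely $|q|<\sqrt2-1$ in the scalar case. For the Fock image in the scalar case, Dykema and Nica \cite{DN} reached $|q|<0.44$. Kennedy and Nica \cite{KN} then proved exactness for all $q$, and Kuzmin \cite{Ku} proved $\cT_T\cong\mathcal E_n$ for all $q$. Kuzmin's theorem is the closest earlier result to part (2). It concerns scalar twists only, and it leaves open the faithfulness of the Fock representation.

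\subsection{Outline of proof}
Let $\F$ be the twisted Fock space and $\theta=\|T\|$. Right creation is a Fredholm operator $J:\F\otimes H\to\F$. Its commutators with the generators of $\cT_T$ have rank $O(n^N)$ and norm $O(\theta^N)$ in degree $N$. This gives the Fredholm module of Proposition \ref{prop:module}. Its degree of summability has the form $\log n/\log\kappa$ found in \cite{Ger} for the full $n$-shift with expansion constant $\kappa$, here with $\kappa=\theta^{-1}$.

Next we multiply on the right by vectors of an arbitrary representation of $\cW_T$. The commutators again decay like $\theta^N$, and this bounds the products of $N$ generators uniformly in $N$. Together with an inversion formula for Wick expansions, it shows that the universal norm of a gauge-invariant polynomial exceeds its Fock norm by a factor at most linear in its length. Taking powers removes the factor, which proves faithfulness. The same formula gives a uniform factorisation of $\F$ into long blocks (Proposition \ref{prop:lower}). From this we see that the gauge-invariant part of $\cT_T$ is UHF modulo compact operators.

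For $A=A_T(\HR)$, we then deform the inner products of $\F$ and $\F\otimes H$ along a parameter $t\in[0,1]$. The deformed spaces carry $*$-homomorphisms from $A$ to operators with coefficients in $A$. At $t=0$ these give our Fredholm module. At $t=1$ the operator $J$ is an exact intertwiner, and its cokernel carries the identity map of $A$. This proves (1). Part (2) then follows from the Kirchberg--Phillips theorem.

Several ingredients have precedents. Essential commutation of left and right operators on the $q$-Fock space was used by Shlyakhtenko \cite{Sh} and in \cite{KN,Ku}, and Schatten estimates for $q$-Gaussians appear in \cite{Av}. For $T=0$ it underlies the duality of Kaminker and Putnam \cite{KP}. Our homotopy is modelled on those of Julg--Valette \cite{JV} and Pimsner \cite{Pi}, and excluding projections by an index is Connes' argument for free groups \cite{Co}. The deformed inner products are Shapovalov-type forms, whose factorisation is akin to identities in \cite{Za,HS}. Passing through a UHF algebra to classification is the strategy of \cite{Ku}. The new steps are the homotopy itself, the comparison of universal and Fock norms, and the use of the uniform block factorisation.

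\subsection{Organisation}
Sections \ref{sec:K} and \ref{sec:fock} collect what we need from $\Kt$-theory and about twisted Fock spaces. Section \ref{sec:comm} contains the commutator estimates and the faithfulness theorem. The deformation is built in Section \ref{sec:deform}, and the remaining results are deduced in Section \ref{sec:main}.

\section{$\Kt$-theoretic preliminaries}\label{sec:K}

\subsection{KK-theory}\label{sec:KK}
We refer to \cite{Bl} for $\KKt$-theory. Tensor products of $C^*$-algebras are spatial, and $\cK$ denotes compact operators. Let $A,B$ be separable unital $C^*$-algebras. Our cycles are triples $(\pi^0,\pi^1,V)$. Here $\pi^\ep:A\to\cB(H^\ep)\otimes B$, for $\ep=0,1$, are unital $*$-homomorphisms, and $V:H^1\to H^0$ is an isometry with finite-dimensional cokernel such that
\[
\pi^0(a)(V\otimes1)-(V\otimes1)\pi^1(a)\in\cK\otimes B\qquad(a\in A).
\]
The operator $\left(\begin{smallmatrix}0&V\\V^*&0\end{smallmatrix}\right)\otimes1$ on $(H^0\oplus H^1)\otimes B$ then defines a class in $\KKt_0(A,B)$. This class is constant along paths of triples for which $V$ and all $\pi^\ep(a)$ are norm continuous. If $V\otimes 1$ intertwines exactly, it is the class of the restriction of $\pi^0$ to $\ker V^*\otimes B$, since the complementary cycle is degenerate.

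\subsection{Summability}
For $B=\mathbb C$, the triple is an even Fredholm module. It is \emph{$p$-summable} on a dense $*$-subalgebra if the displayed operators belong to the Schatten ideal $\mathcal L^p$ for all $a$ in that subalgebra. We use two tools from \cite{Ger}. The first is a simple case of \cite[Lemma 7.4]{Ger}.

\begin{lemma}\label{lem:blocks}
Let $X=\bigoplus_{N\ge0}X_N$, where $\operatorname{rank}X_N\le Cn^N$ and $\|X_N\|\le C\theta^N$. Then $X\in\mathcal L^p$ whenever $n\theta^p<1$.
\end{lemma}

\begin{proof}
We have $\|X\|_p^p=\sum_N\|X_N\|_p^p\le C^{p+1}\sum_N(n\theta^p)^N$.
\end{proof}

\begin{lemma}\label{lem:polar}
Let $\mathcal I$ be $0$ or $\cK\otimes B$, or let $B=\mathbb C$ and $\mathcal I=\mathcal L^p$ with $p>0$. Suppose that $J:H^1\to H^0$ is bounded and bounded below, and that $J\otimes1$ intertwines $\pi^1$ and $\pi^0$ modulo $\mathcal I$ on a $*$-subalgebra of $A$. Then the same is true with the isometry $J(J^*J)^{-1/2}$ in place of $J$.
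\end{lemma}

\begin{proof}
Taking adjoints, we see that $J^*J\otimes1$ commutes with $\pi^1$ modulo $\mathcal I$ on the subalgebra. This property passes to $(J^*J)^{-1/2}\otimes 1$. For closed ideals, use continuous functional calculus. For $\mathcal L^p$, use that $[X,Y]\in\mathcal L^p$ implies $[f(X),Y]\in\mathcal L^p$ for $f$ holomorphic near the spectrum of $X$ \cite[Lemmas 4.9 and 4.12]{Ger}.
\end{proof}

\subsection{Recognising the Cuntz--Toeplitz algebra}
The algebra $\mathcal E_n$ is universal for $n$ isometries with orthogonal ranges. It acts faithfully on the full Fock space over $\mathbb C^n$, where it contains $\cK$, and $\mathcal E_n/\cK=\mathcal O_n$. The following is a standard application of classification.

\begin{prop}\label{prop:recognise}
Let $n\ge2$, and let $\cT\supset\cK$ be a separable unital $C^*$-algebra on a separable Hilbert space. Assume that
\begin{enumerate}[(i)]
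\item $\Kt_1(\cT)=0$ and $\Kt_0(\cT)$ is freely generated by $[1]$;
\item $\cT$ contains isometries $S_1,\dots,S_n$ such that $1-\sum S_iS_i^*$ is a rank one projection;
\item $\cT/\cK$ is generated by the image $\bar S_1$ of $S_1$ and a unital UHF subalgebra $\mathcal C$ with $\bar S_1\mathcal C\bar S_1^*\subset\mathcal C$ and $\bar S_1^*\mathcal C\bar S_1\subset\mathcal C$.
\end{enumerate}
Then $\cT\cong\mathcal E_n$.
\end{prop}

\begin{proof}
Put $\mathcal O=\cT/\cK$. The map $x\mapsto\bar S_1x\bar S_1^*$ is an isomorphism of $\mathcal C$ onto a proper corner of $\mathcal C$. By \cite[Sections 2 and 3]{Ro}, the crossed product of a UHF algebra by such an endomorphism is simple and purely infinite. It is also stably isomorphic to a crossed product of an AF algebra by $\mathbb Z$, so it is nuclear and satisfies the UCT. By simplicity, it is isomorphic to its quotient $\mathcal O$.

A rank one projection has class $(1-n)[1]$ in $\Kt_0(\cT)$. Hence $\Kt_1(\mathcal O)=0$, and $\Kt_0(\mathcal O)\cong\mathbb Z/(n-1)$ is generated by $[1]$. Unital Kirchberg algebras satisfying the UCT are classified by $(\Kt_0,[1],\Kt_1)$ \cite{Ph}. So $\mathcal O\cong\mathcal O_n$, and $\mathcal O$ is generated by Cuntz isometries $t_1,\dots,t_n$.

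The unitary $\sum t_i\bar S_i^*$ is connected to $1$, because $\mathcal O$ is simple and purely infinite with $\Kt_1(\mathcal O)=0$ \cite{Cu}. So it lifts to a unitary $v\in\cT$. The isometries $vS_i$ lift the $t_i$, whence $\cT=C^*(vS_1,\dots,vS_n)+\cK$. Their defect projection has rank one. Therefore the representation of $\mathcal E_n$ that they define is the sum of the Fock representation and one that vanishes on the ideal $\cK\subset\mathcal E_n$. By Voiculescu's theorem \cite{Vo}, this sum is unitarily equivalent to the Fock representation modulo compact operators. The implementing unitary carries $\cT$ onto $\mathcal E_n$.
\end{proof}

\section{Preliminaries on twisted Fock spaces}\label{sec:fock}

From now on $1\le n=\dim H<\infty$ and $\theta=\|T\|<1$, except in Corollaries \ref{cor:infinite} and \ref{cor:gaps}.

\subsection{Braid identities}
Let $T_i$ act as $T$ on legs $i,i+1$ of a tensor power of $H$. Let $\cB_N$ be the unital $*$-algebra on $H^{\otimes N}$ generated by $T_1,\dots,T_{N-1}$. An operator $X$ on $H^{\otimes N}$ also acts on the first $N$ legs of any longer power. We write
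\[
X'=1_H\otimes X
\]
for its shift by one leg, so that $T_i'=T_{i+1}$.

For a permutation $w\in\mathfrak S_N$, let $T_w$ be the product of the $T_i$ along a reduced word for $w$. By the braid relations it does not depend on the word. Put $P_N=\sum_wT_w$ and $\Delta_N=T_{w_0}$, where $w_0$ is the longest element, with $P_0=\Delta_0=1$. Further, let
\begin{gather*}
\Gamma_N=T_N\cdots T_1,\qquad R_N=1+T_1+T_1T_2+\dots+T_1\cdots T_{N-1},\\
\widetilde R_N=1+T_{N-1}+T_{N-1}T_{N-2}+\dots+T_{N-1}\cdots T_1,
\end{gather*}
with $\Gamma_0=1$ and $R_0=\widetilde R_0=0$. The braid relations give $T_i\Gamma_N=\Gamma_NT_{i+1}$ for $i<N$. Hence
\begin{equation}\label{eq:slide}
X\Gamma_N=\Gamma_NX',\qquad \Gamma_N^*X=X'\Gamma_N^*\qquad(X\in\cB_N).
\end{equation}
Directly from the definitions, and by coset decomposition in $\mathfrak S_{N+1}$, we have
\begin{equation}\label{eq:rec}
\begin{gathered}
R_{N+1}=1+T_1R_N'=R_N+\Gamma_N^*,\qquad \widetilde R_{N+1}=\widetilde R_N'+\Gamma_N,\\
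P_{N+1}=P_N'R_{N+1}=P_N\widetilde R_{N+1}.
\end{gathered}
\end{equation}

\begin{thm}[\cite{BS2,Bo}]\label{thm:Boz}
Each $P_N$ is positive and invertible. There is $c\in(0,1]$ such that, for all $N$ and for both $Y=P_N\otimes1$ and $Y=1\otimes P_N$,
\[
cY\le P_{N+1}\le(1-\theta)^{-1}Y.
\]
\end{thm}

Let $\F_N$ be $H^{\otimes N}$ with the inner product $\langle\,\cdot\,,P_N\,\cdot\,\rangle$. The \emph{twisted Fock space} is $\F=\bigoplus_{N\ge0}\F_N$, with $\F_0=\mathbb C\Omega$. Adjoints and norms of elements of $\cB_N$ refer to the undeformed inner product, unless they are regarded as maps between Fock spaces.

By \eqref{eq:slide}, $\Gamma_N$ intertwines $(P_N')^{1/2}$ with $P_N^{1/2}$. Also, $\Delta_N$ commutes with $P_N$, since $\Delta_NT_i=T_{N-i}\Delta_N$. Consequently,
\begin{equation}\label{eq:decay}
\|\Gamma_N^*:\F_N\otimes H\to H\otimes\F_N\|\le\theta^N,\qquad
\|\Delta_N:\F_N\to\F_N\|\le\theta^{N(N-1)/2}.
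\end{equation}

The next lemma restates an alternating sum identity of Solomon, which is also used in \cite{BS2}. We give $\prod_{N\ge0}\cB(H^{\otimes N})$ the associative product $(xy)_N=\sum_jx_j\otimes y_{N-j}$.

\begin{lemma}\label{lem:inverse}
The inverse of $\mathsf e=(P_N^{-1})_N$ is $\mathsf f=((-1)^N\Delta_NP_N^{-1})_N$.
\end{lemma}

\begin{proof}
Let $N\ge1$. For a set $I$ of Coxeter generators of $\mathfrak S_N$, let $P_I$ be the sum of the $T_w$ over the subgroup generated by $I$. Coset decomposition shows that $P_I^{-1}P_N$ is the sum of the $T_w$ over those $w$ with no left descent in $I$. Only for $w_0$ is every generator a descent. So inclusion--exclusion gives
\[
\sum_I(-1)^{|I|}P_I^{-1}P_N=\Delta_N.
\]
The sets $I$ correspond to compositions $N=N_1+\dots+N_r$, with $|I|=N-r$ and $P_I=P_{N_1}\otimes\dots\otimes P_{N_r}$. Thus $\mathsf f=\sum_{r\ge0}(-1)^r(\mathsf e-1)^r=\mathsf e^{-1}$.
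\end{proof}

\subsection{C*-algebras from twists}
Given bounded operators $a_1,\dots,a_n$ on a Hilbert space $W$, put $a(h)=\sum_i\langle e_i,h\rangle a_i$ and define $\ba:H\otimes W\to W$ by $\ba(h\otimes w)=a(h)w$. The relations \eqref{eq:wickcoord} become
\begin{equation}\label{eq:wick}
\ba^*\ba=1+(1\otimes\ba)(T\otimes1)(1\otimes\ba^*).
\end{equation}
They force $\|\ba\|^2\le(1-\theta)^{-1}$, so $\cW_T$ exists. It carries the gauge action $a(h)\mapsto za(h)$, $z\in\mathbb T$.

The creation operators are $\ell(h)\xi=h\otimes\xi$. By \eqref{eq:rec}, the adjoint of $\bl:H\otimes\F\to\F$ equals $R_N$ on $\F_N$, and $\bl$ satisfies \eqref{eq:wick}. This defines the Fock representation $\lambda:\cW_T\to\cT_T$. The gauge action is implemented on $\F$ by the grading.

\begin{definition}\label{def:comp}
A real subspace $\HR\subset H$ is \emph{compatible} with $T$ if, for each $h\in\HR$, there are finitely many $h_\alpha\in\HR$ and self-adjoint $M_\alpha\in\cB(H)$ such that
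\[
T(h\otimes\eta)=\sum_\alpha M_\alpha\eta\otimes h_\alpha\qquad(\eta\in H).
\]
\end{definition}

\begin{example}\label{ex:main}
The subspace $\HR=H$ is compatible with every twist.

Next, let $H=\bigoplus H_i$ and let $(q_{ij})$ be real and symmetric with $\sup|q_{ij}|<1$. Put $T(\xi\otimes\eta)=q_{ij}\,\eta\otimes\xi$ for $\xi\in H_i$ and $\eta\in H_j$. Every sum of real subspaces of the $H_i$ is compatible. Indeed, for $h\in H_i$ we can take the single operator $M$ that equals $q_{ij}$ on $H_j$. This includes the mixed $q$-Gaussian algebras and, with one summand, the $q$-Gaussian and $q$-Araki--Woods \cite{Hi} algebras.

Finally, for general $T$ and $\HR=\operatorname{span}_{\mathbb R}(e_i)$, compatibility means that
\[
\langle e_i\otimes e_j,T(e_k\otimes e_l)\rangle=\langle e_k\otimes e_i,T(e_l\otimes e_j)\rangle .
\]
This is the cyclic symmetry of \cite{BS2}. For crossing symmetry relative to other real subspaces, see \cite{CL}.
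\end{example}

\section{Essential commutation on twisted Fock spaces}\label{sec:comm}

\subsection{A finitely summable Fredholm module}
Define $J:\F\otimes H\to\F$ by $J(\xi\otimes h)=\xi\otimes h$. By Theorem \ref{thm:Boz}, it is bounded and bounded below, with range $\Omega^\perp$. Put $V=J(J^*J)^{-1/2}$.

\begin{prop}\label{prop:module}
The representations $a\mapsto a$ on $\F$ and $a\mapsto a\otimes1$ on $\F\otimes H$, together with $V$, form a Fredholm module over $\cT_T$. It is $p$-summable on the $*$-algebra generated by the $\ell(h)$ whenever $n\theta^p<1$.
\end{prop}

\begin{proof}
Clearly $\ell(h)J=J(\ell(h)\otimes1)$. By \eqref{eq:rec}, on $\F_N\otimes H$ we have
\[
\ell(h)^*J-J(\ell(h)^*\otimes1)=(\langle h|\otimes1)(R_{N+1}-R_N)=(\langle h|\otimes1)\Gamma_N^*.
\]
This map takes values in $\F_N$, so its rank is at most $n^N$. By \eqref{eq:decay}, its norm is at most $\theta^N\|h\|$. Now apply Lemmas \ref{lem:blocks} and \ref{lem:polar}.
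\end{proof}

\subsection{Faithfulness of the Fock representation}
Let $\ba$ be a bounded solution of \eqref{eq:wick} on $W$. Define
\[
\mu_N:\F_N\otimes W\to W,\qquad \mu_N(h_1\otimes\dots\otimes h_N\otimes w)=a(h_1)\cdots a(h_N)w .
\]
These maps intertwine creation operators exactly, that is,
\begin{equation}\label{eq:mucreate}
\ba(1\otimes\mu_{N-1})=\mu_N(\bl\otimes1).
\end{equation}
They intertwine annihilation operators up to an exponentially small error.

\begin{lemma}\label{lem:mu}
There is a constant $m$, depending only on $T$, such that $\|\mu_N\|\le m$ for all $N$. Moreover, for $N\ge1$,
\begin{equation}\label{eq:muannih}
\ba^*\mu_N=(1\otimes\mu_{N-1})(\bl^*\otimes1)+\delta_N,\qquad
\|\delta_N\|\le(1-\theta)^{-1/2}\theta^N\|\mu_N\|.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:wick},
\[
\ba^*\mu_{N+1}=1\otimes\mu_N+(1\otimes\ba)T_1(1\otimes\ba^*\mu_N).
\]
Since $R_{N+1}=1+T_1R_N'$ and $\Gamma_{N+1}^*=T_1(\Gamma_N^*)'$, induction gives the identity in \eqref{eq:muannih} with
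\[
\delta_N=(1_H\otimes\mu_N)(\Gamma_N^*\otimes1_W)(1_{\F_N}\otimes\ba^*).
\]
The bound on $\delta_N$ follows from \eqref{eq:decay}.

Put $g_N=\mu_N^*\mu_N$ and $m_N=\|\mu_N\|$. Consider
\[
Y=\bl^*\otimes1:\F_N\otimes W\to H\otimes\F_{N-1}\otimes W .
\]
By Theorem \ref{thm:Boz}, it is invertible and $\|Y^{-1}\|\le c^{-1/2}$. The adjoint of \eqref{eq:mucreate} reads $Y\mu_N^*=(1\otimes\mu_{N-1}^*)\ba^*$. Combining this with \eqref{eq:muannih}, we get
\[
Yg_NY^{-1}=1\otimes g_{N-1}+(1\otimes\mu_{N-1}^*)\,\delta_NY^{-1}.
\]
The left side has spectral radius $m_N^2$. Therefore
\[
m_N^2\le m_{N-1}^2+C\theta^Nm_{N-1}m_N,\qquad C=(c(1-\theta))^{-1/2}.
\]
It follows that $m_N\le(1+C\theta^N)m_{N-1}$. Since $m_0=1$, we can take $m=\prod_{N\ge1}(1+C\theta^N)$.
\end{proof}

In the Fock representation, $\mu_N$ restricts to the identity map of the underlying vector spaces $\mu_{N,M}:\F_N\otimes\F_M\to\F_{N+M}$. Thus
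\begin{equation}\label{eq:muadj}
\mu_{N,M}^*=(P_N\otimes P_M)^{-1}P_{N+M},\qquad\|\mu_{N,M}\|\le m .
\end{equation}

\begin{thm}\label{thm:faithful}
The Fock representation $\lambda:\cW_T\to\cT_T$ is an isomorphism.
\end{thm}

\begin{proof}
Represent $\cW_T$ faithfully on $W$. Let $\mathcal A_d$ be the span of the monomials $a_{i_1}\cdots a_{i_j}a_{k_j}^*\cdots a_{k_1}^*$ with $0\le j\le d$. The Wick relations give $\mathcal A_d\mathcal A_{d'}\subset\mathcal A_{d+d'}$. They also show that $\bigcup_d\mathcal A_d$ is dense in the gauge-invariant subalgebra. Every $x\in\mathcal A_d$ can be written as
\[
x=\sum_{j=0}^d\mu_j(x_j\otimes1)\mu_j^*,\qquad x_j\in\cB(\F_j).
\]
By Lemma \ref{lem:mu}, $\|x\|\le m^2\sum_j\|x_j\|$.

We recover the $x_j$ from $\lambda(x)$. Let $y_N$ be the restriction of $\lambda(x)$ to $\F_N$, and put $x_j=0$ for $j>d$. By \eqref{eq:muadj},
\[
y_NP_N^{-1}=\sum_{j=0}^N(x_jP_j^{-1})\otimes P_{N-j}^{-1}.
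\]
In other words, $(y_NP_N^{-1})_N=(x_NP_N^{-1})_N\,\mathsf e$. Multiplying on the right by $\mathsf f$ and using Lemma \ref{lem:inverse}, we obtain
\[
x_N=\sum_{k=0}^N(-1)^k\mu_{N-k,k}\,(y_{N-k}\otimes\Delta_k)\,\mu_{N-k,k}^* .
\]
By \eqref{eq:decay}, $\|x_N\|\le m^2\|\lambda(x)\|\sum_{k\ge0}\theta^{k(k-1)/2}$. Hence there is a constant $C$, independent of $d$, such that
\[
\|x\|\le C(d+1)\|\lambda(x)\|\qquad(x\in\mathcal A_d).
\]
Applying this to $(x^*x)^r\in\mathcal A_{2rd}$ gives $\|x\|^{2r}\le C(2rd+1)\|\lambda(x)\|^{2r}$. Taking roots and letting $r\to\infty$, we find $\|x\|=\|\lambda(x)\|$.

So $\lambda$ is injective on the gauge-invariant subalgebra. If $\lambda(a)=0$, then by equivariance $\lambda$ annihilates the gauge average of $a^*a$. This average is therefore zero, and $a=0$.
\end{proof}

\subsection{The gauge-invariant subalgebra}
Iterating Theorem \ref{thm:Boz} gives a lower bound for $\mu_{N,M}$ that decays exponentially in $\min(N,M)$. We need a uniform one.

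\begin{prop}\label{prop:lower}
There is $c_1>0$ such that $P_{N+M}\ge c_1\,P_N\otimes P_M$ for all $N,M\ge0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:inverse}, $\mathsf e=\sum_r(1-\mathsf f)^r$. So $P_L^{-1}$ is the sum of the operators $(-\mathsf f_{k_1})\otimes\dots\otimes(-\mathsf f_{k_r})$ over all compositions $L=k_1+\dots+k_r$. Take $L=N+M$. Either a composition has a cut after leg $N$, or one of its blocks contains both legs $N$ and $N+1$. Sorting by this block gives
\[
P_{N+M}^{-1}=P_N^{-1}\otimes P_M^{-1}-\sum_{i=1}^N\sum_{j=1}^MP_{N-i}^{-1}\otimes\mathsf f_{i+j}\otimes P_{M-j}^{-1}.
\]
Multiply on both sides by $(P_N\otimes P_M)^{1/2}$. The term indexed by $i,j$ becomes $B(1\otimes\mathsf f_{i+j}\otimes1)B^*$, where
\[
B=(P_N\otimes P_M)^{1/2}\,(P_{N-i}^{-1/2}\otimes1\otimes P_{M-j}^{-1/2}).
\]
Theorem \ref{thm:Boz} gives $\|B\|^2\le(1-\theta)^{-i-j}$ and $\|\mathsf f_k\|\le c^{-k}\theta^{k(k-1)/2}$. Therefore
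\[
\big\|(P_N\otimes P_M)^{1/2}P_{N+M}^{-1}(P_N\otimes P_M)^{1/2}\big\|\le1+\sum_{k\ge2}\frac{(k-1)\,\theta^{k(k-1)/2}}{(c(1-\theta))^k}.
\]
The series converges, and we let $c_1^{-1}$ be the right side.
\end{proof}

\begin{prop}\label{prop:UHF}
If $n\ge2$, then $\cT_T$ contains $\cK$ and satisfies conditions (ii) and (iii) of Proposition \ref{prop:recognise}.
\end{prop}

\begin{proof}
By Theorem \ref{thm:Boz}, $\bl$ is bounded below with range $\Omega^\perp$. The components $S_1,\dots,S_n$ of $\bl(\bl^*\bl)^{-1/2}$ are therefore isometries in $\cT_T$ that raise the degree by one. The operator $1-\sum S_iS_i^*$ is the projection onto $\mathbb C\Omega$. As $\Omega$ is cyclic, $\cK\subset\cT_T$.

Let $\cT^0$ be the algebra of degree-preserving elements of $\cT_T$, and let $\mathcal C$ be its image in $\cT_T/\cK$. Both $x\mapsto S_1xS_1^*$ and $x\mapsto S_1^*xS_1$ preserve $\cT^0$. Also, $\ell(h)=(\ell(h)S_1^*)S_1$, so $\cT^0$ and $S_1$ generate $\cT_T$. It remains to show that $\mathcal C$ is UHF.

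Consider the maps $\mu_N$ for $W=\F$. By Lemma \ref{lem:mu} and Proposition \ref{prop:lower}, the operator $g_N=\mu_N^*\mu_N\in\cB(\F_N)\otimes\cT^0$ has spectrum in $[c_1,m^2]$. Thus $w_N=\mu_Ng_N^{-1/2}$ is an isometry onto $\bigoplus_{j\ge N}\F_j$. The formula
\[
\phi_N(z)=w_N(z\otimes1)w_N^*+\cK
\]
then defines a unital $*$-homomorphism $\phi_N:\cB(\F_N)\to\mathcal C$.

Let $x\in\cT^0$ be a polynomial in the generators and their adjoints, and let $y_N$ be its restriction to $\F_N$. Repeated use of \eqref{eq:mucreate} and \eqref{eq:muannih} gives
\[
\|x\mu_N-\mu_N(y_N\otimes1)\|\to0 .
\]
The same holds for $x^*$, so $\|[g_N,y_N\otimes1]\|\to0$. By uniform polynomial approximation on $[c_1,m^2]$, also $\|[g_N^{-1/2},y_N\otimes1]\|\to0$. Hence $\|xw_N-w_N(y_N\otimes1)\|\to0$, and $\phi_N(y_N)$ converges to the image of $x$ in $\mathcal C$.

Every finite subset of $\mathcal C$ is thus arbitrarily close to a unital matrix subalgebra. By Glimm's criterion \cite[Theorem 1.13]{Gl}, $\mathcal C$ is UHF.
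\end{proof}

\section{Deformation of twisted Fock spaces}\label{sec:deform}

We deform the two spaces $\F$ and $\F\otimes H$ simultaneously. Write $\F^\ep=\F\otimes H^{\otimes\ep}$ for $\ep\in\{0,1\}$. Its \emph{degree $N$ part} is $\F_N\otimes H^{\otimes\ep}$, which has $N+\ep$ legs.

\subsection{Deformed inner products}
Fix $\ep$ and $t\in[0,1]$. Put
\[
Z_N=t^2T_{N+1}^{2\ep},\qquad\Lambda_N=t\,\Gamma_{N+\ep},
\]
where $T_{N+1}^0=1$. Then $Z_N$ commutes with $\cB_N$, $Z_{N}'=Z_{N+1}$ and $\Lambda_N^*\Lambda_N=\Gamma_N^*Z_N\Gamma_N$. Define $\Pi_N,D_N,Q_N\in\cB_{N+\ep}$ by $\Pi_0=1$, $D_0=0$ and
\begin{equation}\label{eq:defs}
\begin{gathered}
\Pi_{N+1}=(1-Z_N\Gamma_N)\,\Pi_N',\qquad Q_N=P_N\Pi_N,\\
D_{N+1}=1-\Lambda_N^*\Lambda_N+T_1D_N' .
\end{gathered}
\end{equation}
We add a superscript $\ep$ when both values occur. At $t=0$ we have $Q_N=P_N$ and $D_N=R_N$.

\begin{lemma}\label{lem:gram}
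For all $N\ge0$, we have $Q_{N+1}=Q_N'D_{N+1}$ and $Q_N^*=Q_N$.
\end{lemma}

\begin{proof}
We first prove by induction that
\begin{equation}\label{eq:RPi}
R_{N+1}\Pi_{N+1}=\Pi_N'D_{N+1}.
\end{equation}
For $N=0$, both sides equal $1-Z_0$. Let $N\ge1$. By \eqref{eq:rec} and \eqref{eq:slide},
\[
R_{N+1}Z_N\Gamma_N=(R_N+\Gamma_N^*)Z_N\Gamma_N=Z_N\Gamma_NR_N'+\Lambda_N^*\Lambda_N .
\]
Since $R_{N+1}=1+T_1R_N'$ and $Z_N\Gamma_N=(Z_{N-1}\Gamma_{N-1})'T_1$, this gives
\[
R_{N+1}(1-Z_N\Gamma_N)=1-\Lambda_N^*\Lambda_N+(1-Z_{N-1}\Gamma_{N-1})'\,T_1R_N'.
\]
Multiply on the right by $\Pi_N'$. By \eqref{eq:slide}, $\Lambda_N^*\Lambda_N$ commutes with $\Pi_N'$. By induction $R_N'\Pi_N'=\Pi_{N-1}''D_N'$, and $\Pi_{N-1}''$ commutes with $T_1$. So the right side becomes $\Pi_N'(1-\Lambda_N^*\Lambda_N+T_1D_N')$, which proves \eqref{eq:RPi}. Multiplying \eqref{eq:RPi} on the left by $P_N'$ gives $Q_{N+1}=Q_N'D_{N+1}$.

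Next, we have
\[
D_{N+1}=R_{N+1}-\Gamma_N^*Z_N\widetilde R_{N+1},
\]
because by \eqref{eq:rec} the right side satisfies the recursion defining $D_{N+1}$. Using both factorisations of $P_{N+1}$ in \eqref{eq:rec}, and $\Gamma_N^*Z_NP_N=P_N'\Gamma_N^*Z_N$, we find
\begin{align*}
Q_{N+1}^*&=(\Pi_N^*)'\,(1-\Gamma_N^*Z_N)P_{N+1}\\
&=(\Pi_N^*)'P_N'\,(R_{N+1}-\Gamma_N^*Z_N\widetilde R_{N+1})=(Q_N^*)'D_{N+1}.
\end{align*}
Thus $Q_N$ and $Q_N^*$ satisfy the same recursion with the same initial value.
\end{proof}

The operator $\Pi_N$ is an ordered product of $N$ factors $1-t^2Y_j$, for $0\le j<N$, where $Y_j$ does not depend on $t$ and $\|Y_j\|\le\theta^{j+2\ep}$. If $\ep=0$, the factor with $j=0$ is the scalar $1-t^2$. Let $\Theta_N(t)$ be the product with this scalar factor omitted. If $\ep=1$ or $N=0$, let $\Theta_N(t)=\Pi_N$.

\begin{lemma}\label{lem:theta}
The operators $\Theta^\ep(t)=\bigoplus_N\Theta_N(t)$, for $t\in[0,1]$, form a norm continuous path of bounded positive invertible operators on $\F^\ep$, and $\Theta^\ep(0)=1$.
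\end{lemma}

\begin{proof}
Let $C=\prod_{j\ge1}(1-\theta^j)^{-1}$. In the undeformed norm, the product formula gives
\[
\|\Theta_N(t)^{\pm1}\|\le C,\qquad\|\Theta_N(t)-\Theta_N(t')\|\le\frac{C}{1-\theta}\,|t^2-t'^2| .
\]
By Lemma \ref{lem:gram}, $P_N\Theta_N(t)$ is self-adjoint for $t<1$, and by continuity also for $t=1$. So $\Theta_N(t)$ is self-adjoint on the degree $N$ part of $\F^\ep$. The norm of a self-adjoint operator is its spectral radius, which does not depend on the inner product. Hence both estimates hold on $\F^\ep$ as well. The eigenvalues of $\Theta_N(t)$ are real and non-zero, and they equal $1$ at $t=0$. They therefore stay positive.
\end{proof}

Let $\F_t^\ep$ be $\F^\ep$ with the equivalent inner product $\langle\,\cdot\,,\Theta^\ep(t)\,\cdot\,\rangle$. Define bounded operators on $\F_t^\ep$ by
\[
E_t(h)\xi=\begin{cases}\sqrt{1-t^2}\;h\otimes\xi&\text{if $\ep=0$ and $\xi\in\mathbb C\Omega$},\\ h\otimes\xi&\text{if $\ep=1$ or $\xi$ has positive degree}.\end{cases}
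\]
By Lemma \ref{lem:gram} and continuity in $t$, the adjoint of $\bE_t:H\otimes\F_t^\ep\to\F_t^\ep$ is given in degree $N$ by
\begin{equation}\label{eq:Eadj}
\bE_t^*=\begin{cases}\sqrt{1-t^2}&\text{if $\ep=0$ and $N=1$},\\ D_N&\text{otherwise}.\end{cases}
\end{equation}
For $h,k\in H$, let $L(k,h)$ act in degree $N$ as $(1\otimes\langle k|)\,\Gamma_{N+\ep}\,(|h\rangle\otimes1)$. By \eqref{eq:slide}, this block commutes with $\cB_{N+\ep}$, and in particular with $P_N$ and $\Theta_N(t)$. Hence its adjoint and norm on $\F_t^\ep$ are the undeformed ones, and $L(k,h)$ is bounded.

Whenever we speak of continuity in $t$, we identify $\F_t^\ep$ with $\F^\ep$ through the unitary $\Theta^\ep(t)^{1/2}$. Then $L(k,h)$ is constant, and $E_t(h)$ is norm continuous on $[0,1]$ by Lemma \ref{lem:theta}.

\subsection{Deformed representations}

\begin{prop}\label{prop:pi}
For $t\in[0,1]$ there is a unital $*$-homomorphism $\pi_t^\ep:\cT_T\to\cB(\F_t^\ep)\otimes\cT_T$ such that
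\begin{equation}\label{eq:pi}
\pi_t^\ep(\ell(h))=E_t(h)\otimes1+t\sum_jL(e_j,h)\otimes\ell(e_j).
\end{equation}
The path $t\mapsto\pi_t^\ep(a)$ is norm continuous for every $a\in\cT_T$.
\end{prop}

\begin{proof}
Let $b(h)$ denote the right side of \eqref{eq:pi}, acting on $\F_t^\ep\otimes\F$. By Theorem \ref{thm:faithful}, it suffices to check that $\bb$ satisfies \eqref{eq:wick}. By continuity we may assume $t<1$. If $\ep=0$, we rescale the positive degrees by $(1-t^2)^{-1/2}$. For either $\ep$, the degree $N$ part of $\F_t^\ep$ is then $H^{\otimes(N+\ep)}$ with Gram operator $Q_N$. In this picture $\bE_t$ is concatenation and $\bE_t^*=D_N$ in every degree.

Write $[N,M]$ for the tensor product of this degree $N$ part with $\F_M$. On $H\otimes[N,M]$, the operator $\bb$ has two components: the identity map into $[N+1,M]$, and $\Lambda_N$ into $[N,M+1]$. On $[N,M]$, the operator $\bb^*$ also has two components. The first is $D_N$, with values in $H\otimes[N-1,M]$. The second is $R_M$ on the last $M$ legs followed by $\Lambda_N^*$, with values in $H\otimes[N,M-1]$.

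Put $r=N+\ep$, and let $\rho$ denote $R_M$ acting on the last $M$ legs of $H\otimes[N,M]$. On this space, the two sides of \eqref{eq:wick} have the following components.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
\text{target}&\bb^*\bb&1+(1\otimes\bb)T_1(1\otimes\bb^*)\\ \hline
H\otimes[N+1,M-1]&\Lambda_{N+1}^*\rho&T_1(\Lambda_N^*)'\rho\\
H\otimes[N-1,M+1]&D_N\Lambda_N&\Lambda_{N-1}'T_1D_N'\\
H\otimes[N,M]&D_{N+1}+\Lambda_N^*(1+T_{r+1}\rho)\Lambda_N&1+T_1D_N'+\Lambda_N'T_1(\Lambda_N^*)'\rho
\end{array}
\]
Terms containing $\rho$ are absent if $M=0$, and those containing $D_N$ are absent if $N=0$.

The entries in the first row agree by definition. Those in the second agree by \eqref{eq:slide}, since $\Lambda_{N-1}'T_1=\Lambda_N$. In the third row, $\rho$ commutes with $\Lambda_N$, and $D_{N+1}+\Lambda_N^*\Lambda_N=1+T_1D_N'$ by \eqref{eq:defs}. What remains is the identity
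\[
T_1\cdots T_r\,T_{r+1}\,T_r\cdots T_1=T_{r+1}\cdots T_2\,T_1\,T_2\cdots T_{r+1}.
\]
It holds because both sides come from reduced words for the transposition of $1$ and $r+2$. Finally, continuity in $t$ holds on the generators, and hence on all of $\cT_T$.
\end{proof}

The next lemma is the only place where compatibility is used.

\begin{lemma}\label{lem:coideal}
Let $\HR$ be compatible with $T$ and put $A=A_T(\HR)$. Then $\pi_t^\ep(A)\subset\cB(\F_t^\ep)\otimes A$.
\end{lemma}

\begin{proof}
Fix a real basis $(k_\beta)$ of $\HR$ and let $h\in\HR$. We apply Definition \ref{def:comp} to one leg at a time. Real linear combinations of tensor products of self-adjoint operators are self-adjoint, so we obtain self-adjoint operators $L_{\beta,r}$ on $H^{\otimes r}$ with
\[
\Gamma_r(h\otimes\xi)=\sum_\beta L_{\beta,r}\,\xi\otimes k_\beta\qquad(\xi\in H^{\otimes r}).
\]
Choose $k_\alpha^\vee\in H$ with $\operatorname{Re}\langle k^\vee_\alpha,k_\beta\rangle=\delta_{\alpha\beta}$. Then $L_\alpha=\bigoplus_NL_{\alpha,N+\ep}$ is the real part of $L(k_\alpha^\vee,h)$. Thus it is bounded and self-adjoint on $\F_t^\ep$. Since $\ell$ is linear, $\sum_jL(e_j,h)\otimes\ell(e_j)=\sum_\beta L_\beta\otimes\ell(k_\beta)$. Consequently,
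\begin{equation}\label{eq:pis}
\pi_t^\ep(s(h))=(E_t(h)+E_t(h)^*)\otimes1+t\sum_\beta L_\beta\otimes s(k_\beta),
\end{equation}
which lies in $\cB(\F_t^\ep)\otimes A$.
\end{proof}

\section{$\Kt$-theory and stability}\label{sec:main}

\subsection{The homotopy}
Let $\HR$ be compatible with $T$ and put $A=A_T(\HR)$. We regard $J$ as an operator $J_t:\F_t^1\to\F_t^0$. It is bounded below with range $\Omega^\perp$, and it is norm continuous in $t$ by Lemma \ref{lem:theta}.

\begin{lemma}\label{lem:homotopy}
For every $a\in A$, the operator $\pi_t^0(a)(J_t\otimes1)-(J_t\otimes1)\pi_t^1(a)$ belongs to $\cK\otimes A$. It vanishes at $t=1$.
\end{lemma}

\begin{proof}
It suffices to take $a=s(h)$ and use \eqref{eq:pis}. The operator $J_t$ intertwines the creation operators $E_t(h)$ exactly. It also intertwines the $L_\beta$ exactly, since these are given by the same formula on $H^{\otimes r}$ for both values of $\ep$.

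It remains to consider $E_t(h)^*$. We have $D_1^0-D_0^1=1-t^2$. For $N\ge1$ we have $\Lambda_N^0=\Lambda_{N-1}^1$, so \eqref{eq:defs} gives $D_{N+1}^0-D_N^1=T_1(D_N^0-D_{N-1}^1)'$. Therefore
\[
D_{N+1}^0-D_N^1=(1-t^2)\,\Gamma_N^* .
\]
By \eqref{eq:Eadj}, on the degree $N$ part of $\F_t^1$,
\[
\bE_t^*J_t-(1\otimes J_t)\bE_t^*=\begin{cases}\sqrt{1-t^2}&\text{if }N=0,\\(1-t^2)\,\Gamma_N^*&\text{if }N\ge1.\end{cases}
\]
These blocks have finite rank, and their norms are $O(\theta^N)$ by \eqref{eq:decay} and Lemma \ref{lem:theta}. So the operator is compact, and it is zero at $t=1$.
\end{proof}

\subsection{Main results}

\begin{thm}\label{thm:KK}
Let $\HR$ be compatible with $T$ and put $A=A_T(\HR)$. Let $x\in\KKt_0(A,\mathbb C)$ be the class of the Fredholm module of Proposition \ref{prop:module}, restricted to $A$. Then the unital inclusion $\iota:\mathbb C\to A$ is a $\KKt$-equivalence with inverse $x$. In particular,
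\[
\Kt_0(A)=\mathbb Z[1],\qquad\Kt^0(A)=\mathbb Zx,\qquad\Kt_1(A)=\Kt^1(A)=0 .
\]
If $n\theta^p<1$, every $\Kt$-homology class of $A$ has a representative that is $p$-summable on the polynomials in the $s(h)$.
\end{thm}

\begin{proof}
Since $\ker V^*=\mathbb C\Omega$, we have $[\iota]\otimes_Ax=1$.

Put $V_t=J_t(J_t^*J_t)^{-1/2}$. By Proposition \ref{prop:pi} and Lemmas \ref{lem:coideal}, \ref{lem:homotopy} and \ref{lem:polar}, the triples $(\pi_t^0,\pi_t^1,V_t)$ form a path of cycles for $\KKt_0(A,A)$ as in Subsection \ref{sec:KK}.

At $t=0$, the inner products are those of $\F$ and $\F\otimes H$, and the second term of \eqref{eq:pi} vanishes. So this cycle is our Fredholm module tensored with $1\in A$. Its class is $x\otimes_{\mathbb C}[\iota]$.

At $t=1$, the operator $V_1\otimes1$ intertwines exactly, by Lemmas \ref{lem:homotopy} and \ref{lem:polar}. So the class is that of the restriction of $\pi_1^0$ to $\Omega\otimes A$. We have $E_1(h)\Omega=E_1(h)^*\Omega=0$ and $L(k,h)\Omega=\langle k,h\rangle\Omega$. Hence
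\[
\pi_1^0(s(h))(\Omega\otimes a)=\Omega\otimes s(h)a,
\]
and the class is $1_A$. Thus $x\otimes_{\mathbb C}[\iota]=1_A$.

The last assertion follows from Proposition \ref{prop:module}, by taking direct sums and reversing gradings.
\end{proof}

\begin{remark}
Suppose that a second countable locally compact group $G$ acts unitarily on $H$, preserving $\HR$ and commuting with $T$. All the inner products and the operators $V_t$ are $G$-invariant, and the $\pi_t^\ep$ are covariant. So the same proof shows that $\iota$ is a $\KKt^G$-equivalence.
\end{remark}

\begin{thm}\label{thm:stable}
For every twist $T$ with $\|T\|<1$ on $\mathbb C^n$, we have $\cW_T\cong\cT_T\cong\mathcal E_n$.
\end{thm}

\begin{proof}
The first isomorphism is Theorem \ref{thm:faithful}. If $n=1$, the generator of $\cT_T$ is a weighted shift whose positive weights converge to a positive limit. It therefore generates the Toeplitz algebra $\mathcal E_1$.

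Let $n\ge2$. Condition (i) of Proposition \ref{prop:recognise} holds by Theorem \ref{thm:KK} for $\HR=H$. Conditions (ii) and (iii) hold by Proposition \ref{prop:UHF}.
\end{proof}

We finish with the consequences for Gaussian algebras on any number of generators. The Fock space is defined in the same way when $H$ is infinite-dimensional \cite{BS2}.

\begin{cor}\label{cor:infinite}
Let $H=\bigoplus H_i$ have arbitrary dimension, let $T$ be given by a matrix $(q_{ij})$ as in Example \ref{ex:main}, and let $\HR$ be a sum of real subspaces of the $H_i$. Then $\Kt_0(A_T(\HR))$ is freely generated by $[1]$, and $\Kt_1(A_T(\HR))=0$.
\end{cor}

\begin{proof}
Let $X\subset\HR$ be a finite-dimensional sum of real subspaces of the $H_i$. Let $H_X$ be its complex span and $T_X$ the restricted twist. The operators $\ell(h)$, for $h\in H_X$, satisfy the Wick relations of $T_X$ on $\F$. The resulting representation of $\cW_{T_X}$ contains the Fock representation, so it is faithful by Theorem \ref{thm:faithful}.

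Hence $1$ and the $s(h)$ with $h\in X$ generate a copy of $A_{T_X}(X)$. These subalgebras form a directed family with dense union. The result follows from Theorem \ref{thm:KK} and the continuity of $\Kt$-theory.
\end{proof}

For the $q$-Gaussian and mixed $q$-Gaussian algebras, the vacuum state is a faithful trace \cite{BS2,BKS}. So the following applies to all of them.

\begin{cor}\label{cor:gaps}
Let $A$ be as in Theorem \ref{thm:KK} or Corollary \ref{cor:infinite}, and suppose that its vacuum state $\tau$ is a faithful trace. Then $A$ has no projections other than $0$ and $1$. More generally, the spectrum of a self-adjoint element of $M_k(A)$ has at most $k$ connected components. Each component has mass in $\frac1k\mathbb Z$ for the spectral measure of the normalised trace.
\end{cor}

\begin{proof}
Since $\Kt_0(A)=\mathbb Z[1]$, the trace $\operatorname{Tr}\otimes\tau$ is an integer on every projection of $M_k(A)$. By faithfulness, it is at least $1$ on every non-zero projection. Each non-empty clopen subset of the spectrum has a non-zero spectral projection in $M_k(A)$, and the unit has trace $k$. All the assertions follow.
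\end{proof}

\end{document}
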